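# Almost conformal maps of Hilbert space: an h-principle and the failure of the global homeomorphism theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every local diffeomorphism between separable infinite-dimensional Riemannian Hilbert manifolds becomes $(1+\varepsilon)$-quasiconformal after composition with a smooth diffeomorphism arbitrarily $C^0$-close to the identity. In particular, for every $\varepsilon>0$ there are smooth $(1+\varepsilon)$-quasiconformal local diffeomorphisms $\ell^2\to\ell^2$ that are bounded, others that are surjective but not injective, and others that are bijective but not quasisymmetric. This answers in the negative Zorich's question on the global invertibility of quasiconformal operators. It also shows that metric quasiconformality does not imply quasisymmetry in Hilbert space. By Nevanlinna's theorem, $\varepsilon=0$ is impossible.

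## 1. Introduction

Let $H$ be the real Hilbert space $\ell^2$. The *distortion* of a $C^1$ local diffeomorphism $f$ at $x$ is
$$K_f(x)=\|Df(x)\|\,\|Df(x)^{-1}\|=\lim_{r\to0}\frac{\sup_{|y-x|=r}|f(y)-f(x)|}{\inf_{|y-x|=r}|f(y)-f(x)|}.$$
The map is *$K$-quasiconformal* if $K_f\le K$ at every point.

### Previous results

The global inversion theorems of Hadamard and Lévy, John [Jo] and Plastock [Pl] were unified and extended to metric spaces by Gutú and Jaramillo [GJ]. They hold in any dimension, and their analytic hypothesis is a lower bound on the least stretch $D_x^-f=\|Df(x)^{-1}\|^{-1}$.

In finite dimensions it suffices to control the ratio $K_f=D^+f/D^-f$ of the greatest stretch to the least. Zorich's global homeomorphism theorem [Z1] says that a locally homeomorphic map $\mathbb R^n\to\mathbb R^n$ of bounded distortion is a homeomorphism when $n\ge3$. Martio, Rickman and Väisälä [MRV] strengthened this to a lower bound on the injectivity radius. Moreover, quasiconformal homeomorphisms of $\mathbb R^n$, $n\geq 2$, are quasisymmetric. This goes back to Gehring [Ge], and Heinonen and Koskela [HK] extended it to metric spaces of controlled geometry.

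Two long-standing questions ask whether these principles survive in Hilbert space.

* **Global invertibility** (Zorich; see [Z2, Z3, Z4]). Is every quasiconformal local diffeomorphism $H\to H$ bijective?
* **Quasisymmetry** (a question from Väisälä's dimension-free theory [V1, V2]). Is every homeomorphism of $H$ with bounded pointwise distortion quasisymmetric?

For smooth maps with $K_f\equiv1$ both answers are positive, because Nevanlinna [Ne] proved that Liouville's theorem on conformal maps holds in $H$. Both answers are also positive for the quasi-isometric maps of John [Jo]. In 2021 Zorich [Z4] announced a positive answer to the first question, with an outline of a proof. To my knowledge, no counterexample to either statement was known for any bound on the distortion.

### New results

We show that in infinite dimensions a bound on $K_f$ imposes no topological restriction at all. A *Riemannian Hilbert manifold* here is a separable metrizable $C^\infty$ manifold modelled on $H$, with a continuous Riemannian metric that induces the topology of each tangent space. Distortion is measured in the Riemannian norms.

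**Theorem A.** *Let $f_0:\mathcal M\to\mathcal N$ be a $C^1$ local diffeomorphism between Riemannian Hilbert manifolds. Let $\varepsilon:\mathcal M\to(0,\infty)$ be continuous, and let $W$ be a neighbourhood of the diagonal in $\mathcal M\times\mathcal M$. Then there is a $C^\infty$ diffeomorphism $\varphi$ of $\mathcal M$, with graph in $W$, such that*
$$K_{f_0\circ\varphi}(x)\le1+\varepsilon(x)\qquad\text{for every }x\in\mathcal M.$$

**Corollary B.** *For every continuous $\varepsilon:H\to(0,\infty)$ and each of the following properties, there is a $C^\infty$ local diffeomorphism $f:H\to H$ with $K_f\le1+\varepsilon$ that has this property.*

1. *$f$ is a diffeomorphism onto the open unit ball.*
2. *$f$ is surjective and not injective.*
3. *$f$ is an infinite-sheeted covering of the complement of a closed subspace of codimension two.*
4. *$f$ is a diffeomorphism of $H$ and is not quasisymmetric, even in the weak sense.*

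Thus the global homeomorphism theorem fails in $H$ for every distortion bound greater than $1$. So does Liouville's theorem on bounded entire maps. Rescaling (2) shows that there is no injectivity radius either.

**Corollary C.** *Let $\varepsilon>0$. Two Riemannian Hilbert manifolds are $(1+\varepsilon)$-quasiconformally diffeomorphic if and only if they are homotopy equivalent.*

Corollary B contradicts the statement announced in [Z4], whose definitions are the same as ours. The outline there relies on the assertion that the lift of a two-dimensional plane has quadratic area growth. This assertion fails for the map in (1). The preimage of a plane through the centre of the ball is a complete surface quasiconformally equivalent to a disc, and such a surface cannot have quadratic area growth.

### Method

The proof is a convex integration in the spirit of Nash [Na] and Kuiper [Ku], in codimension zero. Iwaniec [Iw] discovered that oscillations can lower $K_f$ in $\mathbb R^n$ for $n\ge3$; see also [HM]. In finite dimensions the effect is limited: a diffeomorphic limit of $K$-quasiconformal maps is $K^2$-quasiconformal (see [GI]).

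We alternate two operations. The first moves the essential spectrum of the pulled-back metric to the middle of its spectrum, at almost no cost in distortion. It uses a logarithmic version of a cut-off of coordinate tails that goes back to Moulis [Mo]. The second uses the resulting middle directions as room for Kuiper-type corrugations, and lowers the distortion by a definite amount. The corrugations are switched on adaptively, so that their unwanted effects add up to an almost scalar operator. The rule for this is modelled on Blackwell's approachability argument [Bl].

## 2. Preliminaries

Let $(e_n)$ be the standard basis of $H$, and let $\Pi_n$ be the orthogonal projection onto $H_n=\operatorname{span}(e_1,\dots,e_n)$. Inequalities between self-adjoint operators are inequalities of quadratic forms. Smooth means $C^\infty$ in the Fréchet sense, and the diffeomorphisms we construct are smooth. Fix a smooth function $S:\mathbb R\to[0,1]$ with $S=0$ on $(-\infty,0]$, $S=1$ on $[1,\infty)$ and $|S'|\le2$.

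Let $U\subset H$ be open. A *metric* on $U$ is a norm-continuous map $G$ from $U$ to the positive invertible self-adjoint operators on $H$. Put
$$(\varphi^*G)(x)=D\varphi(x)^*G(\varphi(x))D\varphi(x),\qquad k(G)=\tfrac12\log\big(\|G\|\,\|G^{-1}\|\big).$$
Then $k(Df^*Df)=\log K_f$. Multiplying $G$ by a positive function changes neither $k(G)$ nor $k(\varphi^*G)$. If $e^{-a}G\le G'\le e^aG$, then $k(G')\le k(G)+a$.

A *gauge* is a continuous function $\rho:U\to(0,\infty)$. A map $\Phi:U\to H$ is *$\rho$-close to the identity* if $|\Phi(x)-x|\le\rho(x)$ for all $x$. The phrase *arbitrarily close to the identity* means that $\rho$ can be prescribed. We shall deduce Theorem A from the following statement.

**Theorem 2.1.** *For every metric $G$ and every gauge $\varepsilon$ on $U$, there is a diffeomorphism $\varphi$ of $U$, arbitrarily close to the identity, with $k(\varphi^*G)\le\varepsilon$.*

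If $W\subset U\times U$ is an open neighbourhood of the diagonal, then the gauge $\rho(x)=\frac12\min\{1,\operatorname{dist}((x,x),(H\times H)\setminus W)\}$ satisfies
$$|y-x|\le\rho(x)\ \Longrightarrow\ (x,y)\in W.\tag{2.1}$$
So a suitable gauge enforces any open condition on $(x,\Phi(x))$ that holds on the diagonal. In particular, inverses and composites of diffeomorphisms sufficiently close to the identity are as close to the identity as we wish. We write $d(x)=\min\{1,\operatorname{dist}(x,H\setminus U)\}$.

**Lemma 2.2.** *For every gauge $C$ there is a gauge $\rho$ with the following property. If $\Phi:U\to H$ is smooth and $\rho$-close to the identity, and each $D\Phi(x)$ is invertible with $\|D\Phi(x)^{-1}\|\le C(x)$, then $\Phi$ is a diffeomorphism of $U$ onto itself.*

*Proof.* Choose $\rho\le d/2$ such that $|y-x|\le\rho(x)$ implies $C(x)<C(y)+1$. The segment $[x,\Phi(x)]$ lies in $U$. Hence $\Phi$ maps each component of $U$ into itself, and we may assume that $U$ is connected.

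By [GJ, Theorem 2.6], applied to the family of Lipschitz paths, the local homeomorphism $\Phi$ is a covering if the following holds: whenever $p:[0,1]\to U$ is Lipschitz and $q:[0,b)\to U$ is continuous with $\Phi\circ q=p$, the path $q$ has a limit in $U$ at $b$. Along such a lift,
$$C(q(t))\le1+\max C\circ p,\qquad d(q(t))\ge\tfrac23\min d\circ p>0.$$
The first bound makes $q$ Lipschitz, and the second keeps its limit in $U$. Thus $\Phi$ is a covering. It is homotopic to the identity, so it is surjective on fundamental groups and has one sheet. ∎

A *pair* $(F,O)$ consists of sets $F\subset O\subset U$, with $F$ closed in $U$ and $O$ open. A map is *supported in $O$* if it is the identity outside a subset of $O$ that is closed in $U$.

**Lemma 2.3.** *Let $(F,O)$ be a pair and let $r:F\to(0,\infty)$ be any function. There are at most countably many balls $B_j=B(x_j,r_j)\subset O$, with $x_j\in F$ and $r_j\le r(x_j)$, and smooth Lipschitz functions $\chi_j:H\to[0,1]$, with the following properties. The supports $\operatorname{supp}\chi_j\subset B_j$ form a locally finite family in $U$. The sum $\chi=\sum_j\chi_j$ is at most $1$, and equals $1$ on $F$.*

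*Proof.* For each $x\in U$ choose a ball $B(x,r_x)\subset U$. If $x\in F$, take it inside $O$ with $r_x\le r(x)$. Otherwise take it disjoint from $F$. Countably many of the balls $B(x,r_x/3)$ cover $U$; call them $B(x_j,r_j/3)$. Choose smooth Lipschitz functions $g_j$ with values in $[0,1]$, equal to $1$ on $B(x_j,r_j/3)$ and to $0$ outside $B(x_j,r_j/2)$. The functions $\chi_j=g_j\prod_{i<j}(1-g_i)$ form a locally finite partition of unity on $U$. Discard those with $x_j\notin F$. ∎

## 3. Moving the essential spectrum

**Lemma 3.1.** *For every $\eta>0$ there is a bounded smooth map $w:H\to H$ with the following property. For each $z\in H$ there is a self-adjoint operator $\Delta(z)$ such that $0\le\Delta(z)\le I$, the operator $I-\Delta(z)$ has finite rank, and $\|Dw(z)-\Delta(z)\|\le\eta$.*

*Proof.* Let $\ell\ge1$. Put $h(s)=1-S(\ell^{-1}\log s)$ for $s>0$, and $h(s)=1$ for $s\le0$. Define
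$$s_i(z)=\sum_{m\ge i}z_m^2,\qquad w(z)=\sum_ih(s_i(z))\,z_ie_i.$$
Only indices with $s_i<e^\ell$ contribute, so $|w|^2\le e^\ell$. Each point has a neighbourhood on which $s_i<1$ for all $i$ beyond a fixed index. There $w(z)-z$ is a finite sum of smooth terms, so $w$ is smooth.

Let $\Delta(z)$ be the diagonal operator with entries $h(s_i(z))$. The $i$-th coordinate of $(Dw-\Delta)v$ is $2h'(s_i)z_i\sum_{m\ge i}z_mv_m$. Since $|h'(s)|\le2/(\ell s)$,
$$\|Dw-\Delta\|^2\le\frac{16}{\ell^2}\sum_{i:\,1\le s_i\le e^\ell}\frac{s_i-s_{i+1}}{s_i}\le\frac{16(\ell+1)}{\ell^2}.$$
Indeed, the last term of the sum is at most $1$, and each other term is at most $\log(s_i/s_{i+1})$. Take $\ell$ large. ∎

A metric $G$ has *finite type* if it is smooth and every point has a neighbourhood on which $G-I=\Pi_n(G-I)\Pi_n$ for some $n$.

**Proposition 3.2.** *Let $G$ be a metric on $U$, and let $K:U\to[1,\infty)$ be continuous with $K^{-1}\le G\le K$. Let $(F,O)$ be a pair and $0<\delta\le1/100$. There are a diffeomorphism $\Psi$ of $U$, supported in $O$ and arbitrarily close to the identity, and a metric $\widetilde G$ of finite type on $\operatorname{int}F$, such that $k(\Psi^*G)\le\log K+4\delta$ on $U$ and*
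$$e^{-4\delta}K^{-1}\le\widetilde G\le e^{4\delta}K,\qquad e^{-4\delta}\widetilde G\le\Psi^*G\le e^{4\delta}\widetilde G\qquad\text{on }\operatorname{int}F.$$

*Proof.* By continuous functional calculus, the operators
$$C_+=\big((I-G^{-1/2})_+\big)^{1/2},\qquad C_-=\big((G^{-1/2}-I)_+\big)^{1/2}$$
depend continuously on $x$. They satisfy $I-C_+^2+C_-^2=G^{-1/2}$. Put $\gamma=\delta/(100K^3)$. Take a gauge $\rho$ below the prescribed one and below the one that Lemma 2.2 gives for $C=2K^{1/2}$. Require also that $|y-x|\le\rho(x)$ imply $\|G(y)-G(x)\|\le\gamma(x)$.

Apply Lemma 2.3, and write $C_{\pm,j}=C_\pm(x_j)$ and $\gamma_j=\gamma(x_j)/2$. Take the balls so small that, on $B_j$, the gauge $\rho$ is bounded away from zero, $\gamma\ge\gamma_j$, and
$$\|C_\pm-C_{\pm,j}\|\,(\|C_\pm\|+\|C_{\pm,j}\|)\le\gamma_j.$$
Choose $w_j,\Delta_j$ by Lemma 3.1, with a parameter $\eta_j$ such that $\eta_j\|C_{\pm,j}\|^2\le\gamma_j$. Define
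$$\Psi(x)=x+\sum_j\frac{\chi_j(x)}{N_j}\Big[C_{-,j}\,w_j(N_jC_{-,j}x)-C_{+,j}\,w_j(N_jC_{+,j}x)\Big].$$
Choose $N_j$ so large that the $j$-th summand has norm at most $2^{-j}\inf_{B_j}\rho$, and the part of its derivative containing $D\chi_j$ has norm at most $2^{-j}\gamma_j$. Then $\Psi$ is smooth, supported in $O$ and $\rho$-close to the identity. At each $x$ we have $\|D\Psi-A\|\le5\gamma$, where
$$A=I-C_+\Delta_+C_++C_-\Delta_-C_-,\qquad\Delta_\pm=\sum_j\chi_j(x)\Delta_j(N_jC_{\pm,j}x).$$
Note that $0\le\Delta_\pm\le I$.

Let $E_+$ be the spectral subspace of $G(x)$ for $[1,\infty)$, and let $E_-=E_+^\perp$. The operator $C_\pm$ vanishes on $E_\mp$ and has range in $E_\pm$. So the self-adjoint operator $A$ preserves both subspaces, and
$$K^{-1/2}\le G^{-1/2}\le A\le I,\quad I\le G\le K\qquad\text{on }E_+,$$
$$I\le A\le G^{-1/2}\le K^{1/2},\quad K^{-1}\le G\le I\qquad\text{on }E_-.$$
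Thus $A^2\le AGA\le KA^2$ on $E_+$, and $K^{-1}A^2\le AGA\le A^2$ on $E_-$. It follows that
$$\|A^{\pm1}\|\le K^{1/2},\qquad K^{-1}\le AGA\le K.$$
Hence $\|D\Psi^{\pm1}\|\le2K^{1/2}$, and $\Psi$ is a diffeomorphism by Lemma 2.2. Moreover,
$$\|\Psi^*G-AGA\|\le4K\gamma+15K^{3/2}\gamma\le\delta/K.$$
This gives the bound on $k(\Psi^*G)$.

At a point of $F$, the operators $I-\Delta_\pm$ have finite rank. So do $A-G^{-1/2}$ and $AGA-I$. For $y\in\operatorname{int}F$ put $G_y=I+\Pi_n((AGA)(y)-I)\Pi_n$. If $n$ is large, then $\|G_y-\Psi^*G\|<2\delta/K$ at $y$, and hence near $y$. Glue the constant operators $G_y$ with a smooth locally finite partition of unity on $\operatorname{int}F$. This gives a metric $\widetilde G$ of finite type with
$$\|\widetilde G-\Psi^*G\|\le2\delta/K,\qquad\|\widetilde G-AGA\|\le3\delta/K.$$
The remaining inequalities follow. ∎

## 4. Corrugations and their balancing

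Fix $K_0>1$ and a small number $a>0$. For $\theta\in[0,1]$ and $t\in\mathbb T=\mathbb R/2\pi\mathbb Z$, put
$$\beta=a\theta\cos t,\qquad R(\theta)=\Big(\frac1{2\pi}\int_0^{2\pi}\cos\beta\,dt\Big)^{-1},$$
$$u_0=R(\cos\beta-\sin\beta),\qquad u_1=R(\cos\beta+\sin\beta),$$
$$r=R^{-2},\qquad c=1-r,\qquad\sigma=r\sin2\beta.$$
Throughout, $\nu\in\{0,1\}$. Choose $a$, depending only on $K_0$, so small that
$$\tfrac12\le u_\nu\le\tfrac32,\qquad K_0^{-1/2}\le u_1^2/u_0^2\le K_0^{1/2}.\tag{4.1}$$
The function $c$ depends only on $\theta$. We have $0\le c<1$, $|\sigma|\le1$ and $c_1:=c(1)>0$. At $\theta=0$ we have $u_\nu=r=1$ and $c=\sigma=0$. Since $ru_\nu^2=1-(-1)^\nu\sin2\beta$,
$$1-r^2u_\nu^2=c+(-1)^\nu\sigma.\tag{4.2}$$
Both $u_\nu$ and $ru_\nu^2$ have mean $1$ in $t$. Therefore
$$Y_\nu(\theta,t)=\int_0^t(u_\nu-1)\,dt',\qquad X_\nu(\theta,t)=\int_0^t(u_\nu-ru_\nu^2)\,dt'$$
are smooth on $[0,1]\times\mathbb T$. They vanish for $\theta=0$.

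In the construction, $c$ will produce the gain in distortion. The term $\sigma$ is larger, and its sign cannot be controlled. The next lemma makes its total effect almost scalar for every choice of the phases $t$. We write $b\otimes b$ for the operator $v\mapsto\langle b,v\rangle b$.

**Lemma 4.1.** *Let $V$ be a Euclidean space of finite dimension $n\geq1$, and let $\eta>0$. There are a finite ordered set $\mathcal A$, vectors $b_\alpha\in V$, and smooth functions $\Theta_\alpha:[0,1]\times\mathbb T^{\mathcal A}\to[0,1]$ with the following properties. The value $\Theta_\alpha(\chi,t)$ depends only on $\chi$ and on the $t_{\alpha'}$ with $\alpha'<\alpha$. It vanishes when $\chi=0$. At every $(\chi,t)$:*

1. $\sum_{\Theta_\alpha\ne0}b_\alpha\otimes b_\alpha\le\chi I$;
2. $\big\|\sum_\alpha c(\Theta_\alpha)\,b_\alpha\otimes b_\alpha-c_1\chi I\big\|\le\eta$;
3. $\big\|\sum_\alpha\sigma(\Theta_\alpha,t_\alpha)\,b_\alpha\otimes b_\alpha-sI\big\|\le\eta$ *for some $s\in[-\chi,\chi]$.*

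*Proof.* Write $E^\circ=E-\frac1n(\operatorname{tr}E)I$. Let $\mathcal E$ be the compact set of traceless symmetric operators on $V$ of norm at most $2$.

Every $E\in\mathcal E$ has zero diagonal in some orthonormal basis. To see this, choose a unit vector $v$ with $\langle Ev,v\rangle=0$ and apply induction to the compression of $E$ to $v^\perp$. Fix $\eta'>0$. By compactness, there are orthonormal bases $(f_{l,i})_{i\le n}$, $1\le l\le\Lambda$, and smooth functions $\psi_l\ge0$ with $\sum_l\psi_l=1$ on $\mathcal E$, such that
$$E\in\mathcal E,\ \psi_l(E)>0\ \Longrightarrow\ |\langle Ef_{l,i},f_{l,i}\rangle|\le\eta'\ \text{ for all }i.\tag{4.3}$$

Let $M,J$ be large integers. Let $\mathcal A$ consist of the quadruples $\alpha=(m,l,j,i)$ of positive integers with $m\le M$, $l\le\Lambda$, $j\le J$ and $i\le n$, ordered lexicographically. We call $m$ the *round* of $\alpha$. Put $b_\alpha=(MJ)^{-1/2}f_{l,i}$. Starting from $E_0=0$, define for the indices of round $m$
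$$\Theta_\alpha=S\big(J\chi\,\psi_l(E_{m-1}^\circ)-j\big),\qquad E_m=E_{m-1}+\sum_{\alpha\text{ in round }m}\sigma(\Theta_\alpha,t_\alpha)\,b_\alpha\otimes b_\alpha.$$

For fixed $m$ and $l$, the value $\Theta_\alpha$ is nonzero for at most $J\chi\psi_l$ values of $j$. It equals $1$ for at least $J\chi\psi_l-2$ values, and lies strictly between $0$ and $1$ for at most one value. So, as long as $E_{m-1}^\circ\in\mathcal E$, round $m$ contributes at most $(\chi/M)I$ to the sum in (1), and $\|E_m-E_{m-1}\|\le\chi/M$. By induction, $\|E_m\|\le m\chi/M$ and $E_m^\circ\in\mathcal E$ for all $m$. This proves (1). The same count bounds the error in (2) by $2\Lambda/J$.

By (4.3), the Hilbert–Schmidt inner product of $E_{m-1}^\circ$ with $E_m-E_{m-1}$ has absolute value at most $n\eta'/M$. Hence
$$\|E_m^\circ\|_{HS}^2\le\|E_{m-1}^\circ\|_{HS}^2+\frac{2n\eta'}M+\frac n{M^2},$$
and $\|E_M^\circ\|_{HS}^2\le2n\eta'+n/M$. Put $s=\frac1n\operatorname{tr}E_M$. Choosing first $\eta'$ small and then $M,J$ large gives (2) and (3). ∎

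## 5. Lowering the distortion

**Proposition 5.1.** *For every $K_0>1$ there is a number $\omega$, with $0<\omega\le\min\{1,\log K_0\}$, that has the following property. Let $(F,O)$ be a pair in an open set $U$, and let $K:U\to[K_0,\infty)$ be continuous. Let $G$ be a metric of finite type on $O$ with $K^{-1}\le G\le K$. Then there is a diffeomorphism $\varphi$ of $U$, supported in $O$ and arbitrarily close to the identity, such that*
$$k(\varphi^*G)\le\log K-3\omega\ \text{ on }F,\qquad k(\varphi^*G)\le\log K+\omega/2\ \text{ on }O.$$

*Proof.* We use a parameter $T\in(0,1/16]$, which will be small depending only on $K_0$. All constants implied by $\mathcal O(\cdot)$ are absolute. We construct two diffeomorphisms $\Phi_0,\Phi_1$ and take $\varphi=\Phi_1\circ\Phi_0^{-1}$.

Put $G_0=I$, $G_1=G$ and $L=\big((I+G)/(1+K)\big)^{1/2}$. At a given point of $O$, write
$$|v|_\nu^2=\langle G_\nu v,v\rangle,\qquad|v|_*^2=|Lv|^2=\frac{|v|_0^2+|v|_1^2}{1+K}.$$
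Then $|v|_*\le|v|_\nu$ for both values of $\nu$.

**Step 1: construction.** Choose a neighbourhood $F'\subset O$ of $F$ that is closed in $U$. Take a gauge $\rho$ on $O$, as small as we please, and below the gauge that Lemma 2.2 gives on $U$ for $C=4K$. By (2.1) we can require that $x\in O$ and $|x'-x|\le\rho(x)$ imply $x'\in O$ and
$$e^{-T^2}G(x)\le G(x')\le e^{T^2}G(x),\qquad\Big|\log\frac{K(x')}{K(x)}\Big|\le T^2,\qquad x'\in F\Rightarrow x\in F'.\tag{5.1}$$

Apply Lemma 2.3 to $(F',O)$ and put $L_j=L(x_j)$. Take the balls so small that the following hold on $B_j$:

* $G-I=\Pi_{n_j}(G-I)\Pi_{n_j}$ for some $n_j\geq1$;
* $K$, $1/\rho$, $G^{-1}$ and the derivative of $G^{-1}$ are bounded;
* $|(L_j-L)v|\le T|Lv|$ for all $v$.

The operator $L_j$ preserves $V_j=H_{n_j}$. Apply Lemma 4.1 to $V_j$ with $\eta=2^{-j}T$. This gives index sets $\mathcal A_j$, which we take disjoint, together with vectors $b_\alpha$ and functions $\Theta_\alpha$. Assign distinct standard basis vectors $e_\alpha$ to all the indices, with $e_\alpha\perp V_j$ for $\alpha\in\mathcal A_j$. For $\alpha\in\mathcal A_j$ put
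$$\xi_\alpha=\sqrt T\,L_jb_\alpha,\qquad t_\alpha(x)=N_\alpha\langle e_\alpha+\xi_\alpha,x\rangle,\qquad\theta_\alpha(x)=\Theta_\alpha\big(\chi_j(x),(t_{\alpha'}(x))_{\alpha'\in\mathcal A_j}\big).$$
The frequencies $N_\alpha$ are chosen below. Define
$$\Phi_\nu(x)=x+\sum_\alpha\frac1{N_\alpha}\Big[Y_\nu(\theta_\alpha,t_\alpha)\,e_\alpha+X_\nu(\theta_\alpha,t_\alpha)\,G_\nu(x)^{-1}\xi_\alpha\Big].$$
The terms with $\alpha\in\mathcal A_j$ vanish where $\chi_j=0$. So the sum is locally finite, and $\Phi_\nu$ is smooth on $U$ and supported in $O$.

For $v\in H$ write
$$\zeta_\alpha=\langle e_\alpha,v\rangle,\qquad y_\alpha=y_\alpha(v)=\langle\xi_\alpha,v\rangle,\qquad\tau_\alpha=\zeta_\alpha+y_\alpha.$$
A subscript $\alpha$ on $u_\nu,r,c,\sigma$ denotes evaluation at $(\theta_\alpha(x),t_\alpha(x))$. Differentiating only the second arguments of $X_\nu$ and $Y_\nu$ gives the main part of $D\Phi_\nu(x)$:
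$$A_\nu v=v+\sum_\alpha(u_{\nu\alpha}-1)\tau_\alpha e_\alpha+h_\nu,\qquad h_\nu=G_\nu^{-1}\sum_\alpha(u_{\nu\alpha}-r_\alpha u_{\nu\alpha}^2)\tau_\alpha\xi_\alpha.\tag{5.2}$$

The Lipschitz constant of $\theta_\alpha$ involves only the frequencies $N_{\alpha'}$ with $\alpha'<\alpha$ in the same set $\mathcal A_j$. Once these are fixed, the $\alpha$-th summand of $\Phi_\nu$ and its contribution to $D\Phi_\nu-A_\nu$ tend to zero uniformly as $N_\alpha\to\infty$. We can therefore choose the frequencies successively so that, on $O$,
$$|\Phi_\nu(x)-x|\le\rho(x),\qquad\|D\Phi_\nu(x)-A_\nu\|\le T^2/K(x).\tag{5.3}$$
In the operator norm associated with $|\cdot|_\nu$, the last difference is at most $T^2$.

**Step 2: consequences of balancing.** Fix $x\in O$. From now on $\alpha$ ranges over the finitely many indices with $\theta_\alpha(x)\ne0$, since the others contribute nothing to (5.2). We write $|y|$, $|\tau|$, and so on, for the Euclidean norms of the corresponding finite families.

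Let $V$ be the smallest of the spaces $V_j$ with $\chi_j(x)>0$. If there is none, let $V=H$. Then $G(x)$ preserves $V$ and is the identity on $V^\perp$, and each $e_\alpha$ lies in $V^\perp$. So every $v$ has a decomposition
$$v=p+q+\sum_\alpha\zeta_\alpha e_\alpha,\qquad p\in V,\quad q\perp V,\quad q\perp e_\alpha,$$
which is orthogonal for both inner products.

Since $|L_jv|\le2|v|_*$, Lemma 4.1(1) gives
$$|y(v)|\le2\sqrt T\,|v|_*\qquad(v\in H).\tag{5.4}$$
Consider the quadratic forms
$$Q_\nu(v)=\sum_\alpha\big(c_\alpha+(-1)^\nu\sigma_\alpha\big)y_\alpha(v)^2.$$
If $p\in V$ and $\chi_j(x)>0$, then $L_jp\in V_j$ and $|L_jp|^2=(1+\mathcal O(T))|p|_*^2$. Summing Lemma 4.1(2) and (3) over $j$ gives numbers $a_0,a_1$, independent of $p$, with
$$Q_\nu(p)=\big(Ta_\nu+\mathcal O(T^2)\big)|p|_*^2,\qquad|a_\nu|\le2,\qquad a_0+a_1=2c_1\chi(x).\tag{5.5}$$

For every $v'\in H$,
$$\langle G_\nu h_\nu,v'\rangle=\sum_\alpha(u_{\nu\alpha}-r_\alpha u_{\nu\alpha}^2)\,\tau_\alpha\,y_\alpha(v').\tag{5.6}$$
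By (5.4), it follows that $|h_\nu|_\nu=\mathcal O(\sqrt T|\tau|)$. Also $|\tau|\le2|v|_\nu$. Hence, in the $|\cdot|_\nu$ operator norm, $A_\nu$ is within $\mathcal O(\sqrt T)$ of the operator that multiplies each $e_\alpha$ by $u_{\nu\alpha}$ and fixes their orthogonal complement.

For small $T$, (4.1) and (5.3) now show that $A_\nu$ and $D\Phi_\nu(x)$ are invertible, with inverses of $|\cdot|_\nu$ operator norm at most $4$. Thus $\|D\Phi_\nu(x)^{-1}\|\le4K(x)$, and $\Phi_\nu$ is a diffeomorphism of $U$ by Lemma 2.2. In addition,
$$|D\Phi_\nu(x)v|_\nu=(1+\mathcal O(T^2))\,|A_\nu v|_\nu.\tag{5.7}$$

**Step 3: the new norms.** If $\tau=\zeta+y$, then for all real $u,r$,
$$\big(\zeta+(u-1)\tau\big)^2+2(u-ru^2)\tau y=u^2(\tau-ry)^2+(1-r^2u^2)y^2.$$
Put $z_\alpha=\tau_\alpha-r_\alpha y_\alpha=\zeta_\alpha+c_\alpha y_\alpha$. Expand the square of (5.2), using (5.6), this identity and (4.2). The result is
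$$|A_\nu v|_\nu^2=|p|_\nu^2+|q|^2+\sum_\alpha u_{\nu\alpha}^2z_\alpha^2+Q_\nu(v)+\mathcal O(\sqrt T|\tau|^2).\tag{5.8}$$
The error term consists of $|h_\nu|_\nu^2$ and twice the inner product of $h_\nu$ with $\sum(u_{\nu\alpha}-1)\tau_\alpha e_\alpha$.

Let $\mu=(|q|^2+|z|^2)^{1/2}$. Both $|v-p|$ and $|\tau|$ are at most $\mu+|y|$. By (5.4), $|y|\le2\sqrt T(|p|_*+\mu+|y|)$. Since $T\le1/16$, we obtain
$$|v-p|,\ |\tau|\ \le\ 2\mu+4\sqrt T\,|p|_*.$$
Using (5.4) again, together with $2T|p|_*\mu\le T^{3/2}|p|_*^2+\sqrt T\mu^2$, we get
$$Q_\nu(v)-Q_\nu(p)=\mathcal O\big(T|p|_*|v-p|+T|v-p|^2\big)=\mathcal O\big(T^{3/2}|p|_*^2+\sqrt T\mu^2\big).$$
The error in (5.8) satisfies the same bound. Define
$$P_\nu=|p|_\nu^2+Ta_\nu|p|_*^2,\qquad Z_\nu=|q|^2+\sum_\alpha u_{\nu\alpha}^2z_\alpha^2.$$
Then $P_\nu\ge\frac12|p|_*^2$ and $Z_\nu\ge\frac14\mu^2$. So (5.5) and (5.8) give
$$|A_\nu v|_\nu^2=\big(1+\mathcal O(T^{3/2})\big)P_\nu+\big(1+\mathcal O(\sqrt T)\big)Z_\nu.\tag{5.9}$$

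**Step 4: comparison of the norms.** For $p\ne0$, put $\lambda=|p|_1^2/|p|_0^2\in[K^{-1},K]$. Then
$$\frac{P_1}{P_0}=\frac{(1+K)\lambda+Ta_1(1+\lambda)}{(1+K)+Ta_0(1+\lambda)}.$$
This fractional linear function of $\lambda$ lies between its endpoint values
$$\lambda_-=\frac{1+Ta_1}{K+Ta_0},\qquad\lambda_+=\frac{K+Ta_1}{1+Ta_0}.$$
By (4.1), $K_0^{-1/2}Z_0\le Z_1\le K_0^{1/2}Z_0$. On the other hand, $\lambda_\pm=K^{\pm1}(1+\mathcal O(T))$ and $K\ge K_0$. So, if $T$ is small depending only on $K_0$, the ratio of the two $Z$-terms in (5.9) lies in $[\lambda_-,\lambda_+]$, even with their error factors included. Consequently, for all $v\ne0$,
$$\big(1-\mathcal O(T^{3/2})\big)\lambda_-\le\frac{|A_1v|_1^2}{|A_0v|_0^2}\le\big(1+\mathcal O(T^{3/2})\big)\lambda_+.\tag{5.10}$$
By (5.5),
$$\begin{aligned}\frac12\log\frac{\lambda_+}{\lambda_-}&=\log K+\frac12\sum_{\nu=0,1}\log\frac{1+Ta_\nu/K}{1+Ta_\nu}\\&=\log K-Tc_1\chi(x)(1-K^{-1})+\mathcal O(T^2).\end{aligned}\tag{5.11}$$

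Let $\varphi=\Phi_1\circ\Phi_0^{-1}$ and $x'=\Phi_0(x)$. The derivative $D\varphi(x')$ sends $D\Phi_0(x)v$ to $D\Phi_1(x)v$. Put $\omega=\frac14Tc_1(1-K_0^{-1})$. Combining (5.1), (5.7), (5.10) and (5.11), we find
$$k(\varphi^*G)(x')\le\log K(x')-4\omega\chi(x)+\mathcal O(T^{3/2}).$$
Take $T$ so small that the last term is at most $\omega/2$. Every $x'\in O$ arises in this way. If $x'\in F$, then $x\in F'$, so $\chi(x)=1$. This proves both estimates. Finally, $\varphi$ is supported in $O$, and it is arbitrarily close to the identity because $\rho$ was arbitrary. ∎

**Corollary 5.2.** *For every $\kappa>0$ there is $\omega(\kappa)\in(0,\kappa]$ with the following property. For every metric $G$ on $U$ and every pair $(F,O)$, there is a diffeomorphism $\varphi$ of $U$, supported in $O$ and arbitrarily close to the identity, such that*
$$k(\varphi^*G)\le\max\{\kappa,k(G)\}-\omega(\kappa)\ \text{ on }F,$$
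$$k(\varphi^*G)\le\max\{\kappa,k(G)\}+\omega(\kappa)\ \text{ on }O.$$

*Proof.* Let $\omega$ be given by Proposition 5.1 for $K_0=e^\kappa$, and let $\delta=\omega/100$. Multiply $G$ by a positive continuous function so that $\|G\|=\|G^{-1}\|$. Then $K^{-1}\le G\le K$ for $K=\exp\max\{\kappa,k(G)\}$.

Choose a neighbourhood $F'\subset O$ of $F$ that is closed in $U$. Apply Proposition 3.2 to $(F',O)$ to obtain $\Psi$ and $\widetilde G$. Then apply Proposition 5.1 to $\widetilde G$, the function $e^{4\delta}K$ and the pair $(F,\operatorname{int}F')$, to obtain $\varphi'$. Put $\varphi=\Psi\circ\varphi'$.

On $\operatorname{int}F'$ we have $k(\varphi^*G)\le k(\varphi'^*\widetilde G)+4\delta$. This is at most $\log K+8\delta+\omega/2$, and on $F$ it is at most $\log K+8\delta-3\omega$. Outside $\operatorname{int}F'$ we have $k(\varphi^*G)=k(\Psi^*G)\le\log K+4\delta$. ∎

## 6. Proofs of the main results

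### Proof of Theorem 2.1

We iterate Corollary 5.2 in such a way that only finitely many stages act near each point.

Choose a nonincreasing positive sequence $\kappa_m\to0$, $m\ge0$, such that the numbers $\omega_m=\omega(\kappa_m)$ have infinite sum. This is done by repeating each value $1/i$ sufficiently often. Define continuous functions on $U$ by
$$k_0=\max\{\kappa_1,k(G)\},\qquad k_m=\max\{\kappa_{m+1},\,k_{m-1}-\omega_m\}.$$
They are nonincreasing in $m$. They tend to zero pointwise, because $\kappa_m\to0$ and $\sum\omega_m=\infty$. So the functions $l_m=k_m+2\kappa_m+2^{-m}$ decrease strictly to zero. Put
$$F_m=\{l_m\ge\varepsilon\}\quad(m\ge0),\qquad O_m=\{l_{m-1}>\varepsilon\}\quad(m\ge1).$$
Then $F_m\subset O_m\subset F_{m-1}$, and the open sets $U\setminus F_m$ increase to $U$.

Let $\psi_0$ be the identity. Given $\psi_{m-1}$, apply Corollary 5.2 to $\psi_{m-1}^*G$, $\kappa_m$ and $(F_m,O_m)$. Call the resulting diffeomorphism $\varphi_m$, and put $\psi_m=\psi_{m-1}\circ\varphi_m$. For a prescribed gauge $\rho$, take $\varphi_m$ so close to the identity that
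$$|\psi_m(x)-\psi_{m-1}(x)|\le2^{-m}\rho(x),\qquad|\varphi_m^{-1}(x)-x|\le2^{-m}d(x).\tag{6.1}$$
We claim that
$$k(\psi_m^*G)\le k_m\ \text{ on }F_m,\qquad k(\psi_m^*G)\le\varepsilon\ \text{ on }U\setminus F_m.\tag{6.2}$$
This is clear for $m=0$. Assume it for $m-1$. Then $\max\{\kappa_m,k(\psi_{m-1}^*G)\}\le k_{m-1}$ on $O_m$, and there are three cases.

* On $F_m$, the new value of $k$ is at most $k_{m-1}-\omega_m\le k_m$.
* On $O_m\setminus F_m$, it is at most $k_{m-1}+\omega_m\le k_m+2\omega_m\le l_m<\varepsilon$.
* Outside $O_m$ the metric is unchanged. There $k_{m-1}\le l_{m-1}\le\varepsilon$, so the inductive hypothesis gives the bound $\varepsilon$.

This proves (6.2).

On the open set $U\setminus F_m$ we have $\psi_{m'}=\psi_m$ for all $m'\ge m$. Hence $\varphi=\lim\psi_m$ is a smooth injective local diffeomorphism from $U$ into $U$. It satisfies $k(\varphi^*G)\le\varepsilon$, and it is $\rho$-close to the identity.

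To prove surjectivity, let $y\in U$ and put $y_m=\psi_m^{-1}(y)=\varphi_m^{-1}(y_{m-1})$. By (6.1), this sequence is Cauchy and
$$d(y_m)\ge d(y)\prod_{i\ge1}(1-2^{-i})>0.$$
Its limit therefore lies in $U$, and so in one of the open sets $U\setminus F_{m_0}$. For large $m$ we then have $y_m\notin F_m$, and $\varphi(y_m)=\psi_m(y_m)=y$. ∎

### Proof of Theorem A

Eells and Elworthy [EE] proved that every separable metrizable smooth manifold modelled on $H$ is diffeomorphic to an open subset of $H$. So we may assume $\mathcal M=U$. Let $G_0$ be the metric of $\mathcal M$, and let $G_1$ be the pull-back by $f_0$ of the metric of $\mathcal N$.

Theorem 2.1 gives diffeomorphisms $\varphi_0,\varphi_1$, arbitrarily close to the identity, with $k(\varphi_\nu^*G_\nu)\le\frac14\log(1+\varepsilon)$. Put $\varphi=\varphi_1\circ\varphi_0^{-1}$. Distortion is submultiplicative, so
$$\log K_{f_0\circ\varphi}(\varphi_0(x))\le\tfrac12\log(1+\varepsilon(x)).$$
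If $\varphi_0$ and $\varphi_1$ are close enough to the identity, the right side is less than $\log(1+\varepsilon(\varphi_0(x)))$, and the graph of $\varphi$ lies in $W$. ∎

### Proof of Corollary B

Properties (1)–(3) are unchanged by precomposition with a diffeomorphism. By Theorem A, it suffices to find a smooth local diffeomorphism $f_0$ with each of them.

For (1), take $f_0(x)=x/\sqrt{1+|x|^2}$.

For (2) and (3), identify $H$ with $\mathbb C\oplus H$ and put $f_0(\zeta,x)=(g(\zeta),x)$. For (3), take $g(\zeta)=e^\zeta$. For (2), take $g(\zeta)=\int_0^\zeta e^{s^2}\,ds$. This entire function has no critical points. It is not affine, so it is not injective. It is odd and $g(0)=0$, so if it omitted one value it would omit two. By Picard's theorem it is surjective.

For (4), take $f_0(x)=x+x_1^3e_1$. Choose $W$ so that $f=f_0\circ\varphi$ satisfies $|f-f_0|<1$. Then $f$ is a diffeomorphism of $H$, and
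$$\frac{|f(te_1)-f(0)|}{|f(te_2)-f(0)|}\ge\frac{t^3+t-2}{t+2}\longrightarrow\infty\qquad(t\to\infty).$$
Since $|te_1|=|te_2|$, weak quasisymmetry would require this ratio to be bounded. ∎

### Proof of Corollary C

Homotopy equivalent separable metrizable smooth manifolds modelled on $H$ are diffeomorphic [BK, EE]. Apply Theorem A to such a diffeomorphism. The converse is trivial. ∎

## References

[BK] D. Burghelea and N. H. Kuiper, *Hilbert manifolds*, Ann. of Math. 90 (1969), 379–417.

[Bl] D. Blackwell, *An analog of the minimax theorem for vector payoffs*, Pacific J. Math. 6 (1956), 1–8.

[EE] J. Eells and K. D. Elworthy, *Open embeddings of certain Banach manifolds*, Ann. of Math. 91 (1970), 465–485.

[Ge] F. W. Gehring, *Rings and quasiconformal mappings in space*, Trans. Amer. Math. Soc. 103 (1962), 353–393.

[GI] F. W. Gehring and T. Iwaniec, *The limit of mappings with finite distortion*, Ann. Acad. Sci. Fenn. Math. 24 (1999), 253–264.

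[GJ] O. Gutú and J. A. Jaramillo, *Global homeomorphisms and covering projections on metric spaces*, Math. Ann. 338 (2007), 75–95.

[HK] J. Heinonen and P. Koskela, *Quasiconformal maps in metric spaces with controlled geometry*, Acta Math. 181 (1998), 1–61.

[HM] S. M. Hashemi and G. J. Martin, *The generic failure of lower-semicontinuity for the linear distortion functional*, arXiv:2302.01446.

[Iw] T. Iwaniec, *The failure of lower semicontinuity for the linear dilatation*, Bull. London Math. Soc. 30 (1998), 55–61.

[Jo] F. John, *On quasi-isometric mappings, I*, Comm. Pure Appl. Math. 21 (1968), 77–110.

[Ku] N. H. Kuiper, *On $C^1$-isometric imbeddings I, II*, Indag. Math. 17 (1955), 545–556, 683–689.

[Mo] N. Moulis, *Approximation de fonctions différentiables sur certains espaces de Banach*, Ann. Inst. Fourier 21 (1971), no. 4, 293–345.

[MRV] O. Martio, S. Rickman and J. Väisälä, *Topological and metric properties of quasiregular mappings*, Ann. Acad. Sci. Fenn. Ser. A I 488 (1971).

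[Na] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954), 383–396.

[Ne] R. Nevanlinna, *On differentiable mappings*, in: Analytic Functions, Princeton Math. Series 24 (1960), 3–9.

[Pl] R. Plastock, *Homeomorphisms between Banach spaces*, Trans. Amer. Math. Soc. 200 (1974), 169–183.

[V1] J. Väisälä, *Free quasiconformality in Banach spaces I*, Ann. Acad. Sci. Fenn. Ser. A I Math. 15 (1990), 355–379.

[V2] J. Väisälä, *The free quasiworld. Freely quasiconformal and related maps in Banach spaces*, Banach Center Publ. 48 (1999), 55–118.

[Z1] V. A. Zorich, *A theorem of M. A. Lavrent'ev on quasiconformal space maps*, Math. USSR-Sb. 3 (1967), 389–403.

[Z2] V. A. Zorich, *The global homeomorphism theorem for space quasiconformal mappings, its development and related open problems*, Lecture Notes in Math. 1508 (1992), 132–148.

[Z3] V. A. Zorich, *Quasi-conformal maps and the asymptotic geometry of manifolds*, Russian Math. Surveys 57 (2002), 437–462.

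[Z4] V. A. Zorich, *Invertibility of quasiconformal operators*, arXiv:2108.01408 (2021).
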